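# A power saving in the two-point Weyl law for typical metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Canzani and Hanin proved that the remainder in the two-point Weyl law is $o(\lambda^{n-1})$ near a non self-focal point. Outside special geometries, later improvements gain at most a factor $\log\lambda$. We show that on every closed manifold, and in every conformal class, almost every $C^k$ metric ($k$ large) has remainder $O(\lambda^{n-1-\delta})$ uniformly on $M\times M$, for any given $\delta<\frac{n-1}{2k+1}$. For $C^\infty$ metrics we gain any prescribed factor $\lambda^{o(1)}$, with all derivatives. We also show that the hypothesis of Canzani and Hanin alone implies no rate.

## 1. Introduction

Let $M$ be a closed connected smooth manifold of dimension $n\ge2$. For a metric $g$, let $\Delta_g\ge 0$ be the Laplacian and $P=\sqrt{\Delta_g}$. Let $e_j$ be a real orthonormal basis with $Pe_j=\lambda_je_j$. Put
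$$E_\lambda(x,y)=\sum_{\lambda_j\le\lambda}e_j(x)e_j(y),\qquad W_\lambda(r)=\frac1{(2\pi)^n}\int_{\xi\in\mathbb R^n,\,|\xi|<\lambda}e^{ir\xi_1}\,d\xi,$$
$$R_g(x,y,\lambda)=E_\lambda(x,y)-W_\lambda(d_g(x,y)).$$
When $d_g(x,y)$ is less than the injectivity radius, $R_g$ is the remainder studied by Canzani and Hanin [CH1]. Their main theorem improves Hörmander's bound $O(\lambda^{n-1})$ [H1]. Suppose that $x_0$ is *non self-focal*, meaning that the directions of geodesic loops at $x_0$ have measure zero. Then
$$\sup_{x,y\in B(x_0,r_\lambda)}|R_g(x,y,\lambda)|=o(\lambda^{n-1})\qquad\text{whenever } r_\lambda\to0. \tag{1.1}$$

### 1.1. Previous results

* Canzani and Hanin [CH2] extended (1.1) to all derivatives.
* On manifolds without conjugate points, Keeler [K] proved a two-point Weyl law with remainder $O(\lambda^{n-1}/\log\lambda)$, including derivatives. This extends on-diagonal results of Bérard [Be] and Bonthonneau [Bo].
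* Canzani and Galkowski [CG1, Theorem 3] improved (1.1) by a factor of at most $C\log\lambda$, under a quantitative non-looping hypothesis at $x_0$.
* For typical metrics on an arbitrary manifold, the best result I know concerns only the eigenvalue counting function. Canzani and Galkowski [CG2] obtain the remainder $O(\lambda^{n-1}/(\log\lambda)^{1/\Omega})$, with $\Omega=\Omega(n,k)>1$, for a "predominant" set of $C^k$ metrics with $k$ large. They note that a power saving for typical metrics has long been expected.

Power savings are known on special manifolds, such as flat tori and products of spheres; see [Z, §1.4] for a recent account. Dimakis [D] gives a power saving for $E_\lambda(x,y)$ at almost every fixed $y\ne x$, but it is not uniform and does not reach the diagonal. Ingremeau and Vogel [IV] obtain polynomial sup-norm improvements for a frequency-dependent random pseudodifferential operator that is unitarily conjugate to the Laplacian.

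### 1.2. New results

**Theorem 1.** *There is $k_0=k_0(n)$ with the following property. Let $k\ge k_0$ be an integer and let $0<\delta<\frac{n-1}{2k+1}$. There is a Borel probability measure $\mu$ on $C^k(M)$ such that, for every $C^k$ metric $g_0$ and $\mu$-almost every $\phi$, the metric $g=e^{2\phi}g_0$ satisfies*
$$\sup_{x,y\in M}|R_g(x,y,\lambda)|=O(\lambda^{n-1-\delta}).$$

**Theorem 2.** *Let $\Lambda:[1,\infty)\to[1,\infty)$ be continuous and nondecreasing, with $\Lambda(\lambda)=\lambda^{o(1)}$. There is a Borel probability measure $\mu$ on $C^\infty(M)$ such that, for every smooth metric $g_0$ and $\mu$-almost every $\phi$, the metric $g=e^{2\phi}g_0$ satisfies*
$$\sup_{x,y\in M}|R_g(x,y,\lambda)|=O\Big(\frac{\lambda^{n-1}}{\Lambda(\lambda)}\Big).$$
*Moreover, for every $r\geq 1$,*
$$\sup_{d_g(x,y)\le\frac12\operatorname{inj}(g)}|\nabla^r_{x,y}R_g(x,y,\lambda)|=O\Big(\frac{\lambda^{n-1+r}}{\Lambda(\lambda)}\Big).$$

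The implied constants depend on $g$. One admissible choice is $\Lambda(\lambda)=\exp((\log\lambda)^{0.99})$, which grows faster than every power of $\log\lambda$.

**Local form.** Let $Z\subset U\subset M$, with $Z$ compact and $U$ open. In both theorems $\mu$ can be carried by functions supported in $U$, and the estimates then hold for $x,y\in Z$. So a perturbation inside an arbitrarily small ball around $x_0$ upgrades (1.1) on a fixed neighbourhood of $x_0$. We prove this form; the theorems are the case $Z=U=M$.

Since $\mu$ does not depend on $g_0$, the good metrics are *prevalent* in every conformal class, in the sense of [HSY]. They are also dense. Indeed, let $\mathcal V$ be a neighbourhood of $0$ in $C^k$ or $C^\infty$. By separability, $\mu(\phi_0+\mathcal V)>0$ for some $\phi_0$, and we apply the theorem to $e^{-2\phi_0}g_0$. In particular, the logarithmic bounds of Bérard and Keeler are improved for a dense set of negatively curved metrics.

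**Corollary 3.** *Let $g$ be as in Theorem 1 or 2, and let $\varepsilon(\lambda)=\lambda^{-\delta}$ or $1/\Lambda(\lambda)$ respectively. Then*
$$\#\{j:\lambda_j\le\lambda\}=\operatorname{vol}_g(M)\,W_\lambda(0)+O(\varepsilon(\lambda)\lambda^{n-1}),\qquad \|e_j\|_\infty=O\big(\varepsilon(\lambda_j)^{1/2}\lambda_j^{(n-1)/2}\big).$$
*Uniformly in $x,y\in M$ and $0<\eta\le1$, with $d=d_g(x,y)$,*
$$E_{\lambda+\eta}(x,y)-E_\lambda(x,y)=\frac{\eta\lambda^{n-1}}{(2\pi)^{n/2}}\,\frac{J_{(n-2)/2}(\lambda d)}{(\lambda d)^{(n-2)/2}}+O(\varepsilon(\lambda)\lambda^{n-1}).$$

Thus, for the metrics of Theorem 1, the scaling limit of [CH1] holds on polynomially short frequency windows.

Any quantitative improvement of (1.1) has to exclude some of the metrics allowed in [CH1].

**Proposition 4.** *Let $\Lambda\geq1$ be continuous with $\Lambda(\lambda)\to\infty$. There is a smooth metric $g$ on $S^2$ with a non self-focal point $x_0$ such that $R_g(x_0,x_0,\lambda)\ne O(\lambda/\Lambda(\lambda))$.*

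We do not obtain a fixed power saving in the $C^\infty$ category, and we do not claim that the exponent in Theorem 1 is optimal.

### 1.3. The idea

A power saving requires control of waves for times $T=\lambda^c$, far beyond the range of known parametrices. We obtain it without any information about long geodesics.

At frequency $\lambda$, a small conformal change acts like a potential $\sum_Q\omega_QV_Q$, where the $V_Q\ge0$ form a fine partition of unity. Take the Fourier transform of the propagator in the parameters $\omega_Q$. The dual variable $s_Q$ is the time spent in the cell $Q$, so $s_Q\ge0$ and $\sum s_Q\le T$. This support property is exact for all times.

Now cut the wave leaving a point into $N$ thin sectors. The $j$-th piece begins by spending a fixed time in the $j$-th tube, and positivity prevents later propagation from cancelling that time. One vector $s$ can spend a fixed time in only $O(T)$ tubes. Hence the $N$ pieces are almost orthogonal as functions of $\omega$, and their sum has cancellation when $T\ll N$.

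Several ingredients are borrowed. The Tauberian reduction follows the wave method of [H1]. Random bumps that change phases but hardly change trajectories appear in [IV] and [M]. Positivity of the single-site potentials also underlies Wegner's estimate [W]. Lemma 8 uses the orthogonality argument of Fefferman [F] and Córdoba. The notation $\prec$ and the use of a self-improving bound come from random matrix theory [EKY].

## 2. Short times

We write $\hat m(s)=\int m(t)e^{-its}dt$ and $\langle s\rangle=1+|s|$. An exponent $\pm\infty$ means that the bound holds for every finite exponent of that sign.

Fix a smooth reference metric $g_*$, which defines the $C^j$ norms. Fix $\zeta\in C_c^\infty(U;[0,1])$ equal to $1$ near $Z$. Let
$$\mathcal G(K)=\{g:\ \|g\|_{C^{k_0}}\le K,\ g\ge K^{-1}g_*\}.$$
In §§2–5 the number $K$ is fixed, and all constants are uniform over $\mathcal G(2K)$. Choose $\tau\in(0,1)$ so that the following hold for all $g\in\mathcal G(2K)$:

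* the injectivity radius exceeds $10\tau$;
* each $\exp_y$ is $2$-bi-Lipschitz on the ball of radius $10\tau$;
* $\zeta=1$ within distance $2\tau$ of $Z$.

For an even function $f$, put $Df(s)=-f'(s)/(2s)$ and
$$\mathcal K[f](r)=\frac1{(2\pi)^n}\int_{\mathbb R^n}e^{ir\xi_1}f(|\xi|)\,d\xi=\frac1{(2\pi)^n}\int_0^\infty f(s)\,\mathsf j(sr)\,s^{n-1}ds,$$
where $\mathsf j(u)=\int_{S^{n-1}}e^{iuv_1}dv$. We use the standard Bessel estimates
$$\mathsf j(u)=\sum_\pm c_\pm u^{-\frac{n-1}2}e^{\pm iu}+O(u^{-\frac{n+1}2}),\qquad |\mathsf j(u)|+|\mathsf j'(u)|\le C\langle u\rangle^{-1/2},\qquad |W_\lambda(r)|\le C\lambda^n\langle\lambda r\rangle^{-3/2}.$$
For bounded $r\ge0$ they give
$$|\partial_s(s^{n-1}\mathsf j(sr))|\le C\langle s\rangle^{n-3/2}. \tag{2.1}$$

The Hadamard parametrix ([H2, §17.4], [S, Chapters 2–3]) states that, for $|t|\le8\tau$ and $d=d_g(x,y)$,
$$\cos(tP)(x,y)=\sum_{\nu=0}^{\nu_0}\alpha_\nu(x,y)\,\mathcal K[D^\nu\cos(t\,\cdot)](d)+O(|t|). \tag{2.2}$$
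Each term of the sum is a distribution supported in $d\le|t|$. The $\alpha_\nu$ are bounded for $d\le 8\tau$. The leading coefficient is $\alpha_0=\Theta^{-1/2}=1+O(d^2)$, where $\Theta$ is the Jacobian of $\exp_y$ at $\exp_y^{-1}x$.

This construction uses only finitely many derivatives of $g$. Take $\nu_0=2n+2$. The $\alpha_\nu$ come from finitely many transport equations along short geodesics. The remainder solves the wave equation with zero Cauchy data and source $-(\Delta_x\alpha_{\nu_0})\mathcal K[D^{\nu_0}\cos(t\,\cdot)](d)$. This source is bounded in $C^n$, because $|D^\nu\cos(ts)|\le Ct^{2\nu}\langle ts\rangle^{-\nu}$. The energy inequality in $H^n$ and Sobolev embedding then give the error $O(|t|)$. We fix $k_0=k_0(n)\ge10n$ so large that these steps, and elliptic estimates up to $H^{n+2}$, hold uniformly on each $\mathcal G(K)$.

Suppose that $f(s)=\int F(t)\cos(ts)\,dt$, with $F$ smooth and supported in $[-8\tau,8\tau]$. Then (2.2) gives
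$$f(P)(x,y)=\sum_{\nu\le\nu_0}\alpha_\nu(x,y)\,\mathcal K[D^\nu f](d)+O\Big(\int|tF(t)|\,dt\Big). \tag{2.3}$$
In our applications, $\int|tF|=O(1)$, and every derivative of $f$ of order at least one is $O(\langle s-\lambda\rangle^{-\infty})$ on $s\ge0$. Using the evenness of $f$ near $s=0$, we get
$$D^\nu f(s)=O(\lambda^{-\nu}\langle s-\lambda\rangle^{-\infty})\qquad(\nu\ge1,\ s\ge0). \tag{2.4}$$

Fix a real even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Define the smoothed projector $E_\lambda^T=f_{\lambda,T}(P)$, where
$$f_{\lambda,T}(s)=\frac1\pi\int\chi(t/T)\frac{\sin\lambda t}{t}\cos(ts)\,dt.$$
This function is the convolution of $1_{[-\lambda,\lambda]}$ with $\frac T{2\pi}\hat\chi(T\,\cdot)$. Therefore
$$f_{\lambda,T}(s)-1_{[0,\lambda]}(s)=w(T(s-\lambda))-w(T(s+\lambda))\qquad(s\ge0). \tag{2.5}$$
Here $w(u)=\frac1{2\pi}\int_u^\infty\hat\chi-1_{u\le0}$ is rapidly decreasing, and it is odd away from $0$.

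Fix also $a\in C_c^\infty(\tau,2\tau)$ with $a\ge0$ and $\int a=1$. Put $b=\hat a$ and
$$u_y=\lambda^{-\frac{n-1}2}\sum_jb(\lambda_j-\lambda)\,e_j(y)\,e_j.$$

**Lemma 5.** *The following hold uniformly for $g\in\mathcal G(2K)$, $x,y\in M$ and $\lambda\ge1$.*

*(a) $\sum_{|\lambda_j-\lambda|\le1}e_j(x)^2\le C\lambda^{n-1}$.*

*(b) $E_\lambda^{4\tau}(x,y)=W_\lambda(d_g(x,y))+O(\lambda^{n-3/2})$.*

*(c) $u_y=\mathcal A_g(\cdot,y)e^{i\lambda d_g(\cdot,y)}+O_{L^2}(\lambda^{-1/2})$, where $\mathcal A_g=c_n\,\alpha_0\,d_g^{-(n-1)/2}a(d_g)$ and $c_n$ depends only on $n$.*

*Proof.* (a) Choose an even $\rho\ge0$ with $\rho\ge1$ on $[-1,1]$ and $\hat\rho\in C_c^\infty(-\tau,\tau)$. Apply (2.3) to $f(s)=\rho(s-\lambda)+\rho(s+\lambda)$.

(b) Apply (2.3) to $f=f_{\lambda,4\tau}$. If $d>8\tau$, the sum vanishes and $W_\lambda(d)=O(\lambda^{n-3/2})$. Suppose $d\le8\tau$. The terms with $\nu\ge1$ are $O(\lambda^{n-2})$ by (2.4). Since $\int w=0$, formulas (2.5) and (2.1) give $\mathcal K[f](d)=W_\lambda(d)+O(\lambda^{n-3/2})$. Finally,
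$$|(\alpha_0-1)W_\lambda(d)|\le Cd^2\lambda^n\langle\lambda d\rangle^{-3/2}\le C\lambda^{n-3/2}.$$

(c) Apply (2.3) with $F(t)=2a(t)e^{i\lambda t}$, so that $f(s)=b(s-\lambda)+b(-s-\lambda)$. By (a), the kernel of $b(-P-\lambda)$ is $O(\lambda^{-\infty})$. By (2.4) and Plancherel's theorem in normal coordinates, the terms with $\nu\ge1$ are $O_{L^2}(\lambda^{(n-3)/2})$.

For $1/\lambda\le r\le 8\tau$, insert the expansion of $\mathsf j$ into $\mathcal K[f](r)$ and replace $s^{(n-1)/2}$ by $\lambda^{(n-1)/2}$. Then use $\int b(s-\lambda)e^{\pm isr}ds=2\pi a(\pm r)e^{\pm i\lambda r}$. For $r\le1/\lambda$, use the trivial bound $O(\lambda^{n-1})$. In both cases
$$\mathcal K[f](r)=c_n(\lambda/r)^{\frac{n-1}2}a(r)e^{i\lambda r}+O\big(\lambda^{n-1}\langle\lambda r\rangle^{-\frac{n+1}2}\big).$$
This error and the error $O(1)$ in (2.3) are both $O_{L^2}(\lambda^{(n-2)/2})$. Divide by $\lambda^{(n-1)/2}$. ∎

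Write $\int_{[y,z]}$ for the integral, with respect to $g$-arclength, along the minimizing $g$-geodesic from $y$ to $z$.

**Lemma 6.** *Let $g$ and $\tilde g=e^{2\phi}g$ lie in $\mathcal G(2K)$, with $\|\phi\|_{C^2}$ small. If $d_g(z,y)\le3\tau$, then*
$$d_{\tilde g}(z,y)=d_g(z,y)+\int_{[y,z]}\phi+O(\|\phi\|_{C^1}^2),\qquad \mathcal A_{\tilde g}(z,y)=\mathcal A_g(z,y)+O(\|\phi\|_{C^2}).$$

*Proof.* Let $\gamma,\tilde\gamma:[0,1]\to M$ be the two minimizing geodesics from $y$ to $z$. The Christoffel symbols of $g$ and $\tilde g$ differ by $O(\|\phi\|_{C^1})$. By Gronwall's inequality, so do their short geodesics with a common initial velocity. Since $\exp_y$ is bi-Lipschitz, the initial velocities of $\gamma$ and $\tilde\gamma$ differ by $O(\|\phi\|_{C^1})$. Hence $\gamma$ and $\tilde\gamma$ are $O(\|\phi\|_{C^1})$-close in $C^1$.

Integrating with respect to $g$-arclength, we get
$$d_{\tilde g}\le\int_\gamma e^\phi\le d_g+\int_\gamma\phi+C\|\phi\|_{C^0}^2,$$
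$$d_{\tilde g}=\int_{\tilde\gamma}e^\phi\ge d_g+\int_{\tilde\gamma}\phi\ge d_g+\int_\gamma\phi-C\|\phi\|_{C^1}^2.$$
The linearized geodesic equations along $\gamma$ and $\tilde\gamma$ have coefficients that differ by $O(\|\phi\|_{C^2})$. By Gronwall's inequality the Jacobians $\Theta$ also differ by $O(\|\phi\|_{C^2})$. This gives the second claim. ∎

## 3. Reduction to one long-time quantity

For $T\ge4\tau$ and $\lambda\in\mathbb R$, put
$$\beta_T(s)=\int_0^Te^{-its}dt,\qquad Y_T(x,y,\lambda)=\sum_j(b^2\beta_T)(\lambda_j-\lambda)\,e_j(x)e_j(y).$$
Lemma 5(a) gives $|Y_T|\le CT\langle\lambda\rangle^{n-1}$. For $\lambda\geq1$ we also have
$$\lambda^{1-n}Y_T(x,y,\lambda)=\int_Mu_y\cdot\beta_T(P-\lambda)u_x\,dv_g. \tag{3.1}$$
There is no complex conjugate in (3.1).

Let $h>0$ be small. For a compact interval $J\subset(0,\infty)$, define
$$\mathcal Y_T(J)=h^{n-1}\sup\{|Y_T(x,y,\lambda)|:\ x,y\in Z,\ h\lambda\in J\}.$$
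Below, $J'\subset(0,\infty)$ denotes a compact interval whose interior contains $J$.

**Lemma 7.** *Let $4\tau\le T\le1/h$ and put $B=1+\log(1/h)\,\mathcal Y_T(J')$. For $x,y\in Z$ and $h\lambda\in J$ the following hold.*

*(a) $h^{n-1}|E_\lambda(x,y)-E_\lambda^T(x,y)|\le CB/T$.*

*(b) $\|\beta_T(P-\lambda)u_x\|_{L^2}^2\le CBT$.*

*(c) If $T\ge16\tau$, then $h^{n-1}|E_\lambda^{T/2}(x,y)-E_\lambda^{T/4}(x,y)|\le C\mathcal Y_T(J')/T+Ch$.*

*Proof.* The function $b^2\beta_T$ is the Fourier transform of $a*a*1_{[0,T]}$, which equals $1$ on $[4\tau,T]$. So every smooth $m$ supported in $[4\tau,T]$ satisfies $\hat m=\frac1{2\pi}\hat m*(b^2\beta_T)$. Consequently
$$\hat m(P-\lambda)(x,y)=\frac1{2\pi}\int\hat m(s)\,Y_T(x,y,\lambda+s)\,ds.$$
Suppose that $\|m^{(r)}\|_{L^1}\le C_r$ for all $r\ge1$, so that $|\hat m(s)|\le C_r|s|^{-r}$. Where $h(\lambda+s)\notin J'$ we have $|s|\ge c/h$. Therefore
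$$h^{n-1}|\hat m(P-\lambda)(x,y)|\le\|\hat m\|_{L^1}\mathcal Y_T(J')+O(h^\infty). \tag{3.2}$$

For (c), take $m(t)=1_{t>0}(\chi(2t/T)-\chi(4t/T))/t$. It is supported in $[T/4,T]$, and scaling gives $\|\hat m\|_{L^1}=C/T$. Moreover
$$f_{\lambda,T/2}(s)-f_{\lambda,T/4}(s)=\tfrac1\pi\operatorname{Im}\big(\hat m(s-\lambda)+\hat m(-s-\lambda)\big).$$
The second term contributes $O(h^\infty)$ by Lemma 5(a). So (c) follows from (3.2).

Next choose a real even $\eta\in C_c^\infty(-1,1)$ with $\hat\eta\ge0$ everywhere and $\hat\eta\ge1$ on $[-1,1]$. Write
$$\eta(t/T)=\eta(t/T)\chi(t/4\tau)+m(t)+m(-t),$$
with a new function $m$ supported in $[4\tau,T]$. The first term is bounded in the Schwartz class, uniformly in $T$, so Lemma 5(a) controls it. We have $\|m\|_{L^1}\le CT$ and $\|m^{(r)}\|_{L^1}\le C_r$ for $r\ge1$, which gives $\|\hat m\|_{L^1}\le C\log(1/h)$. The contributions of $m(t)$ and $m(-t)$ are complex conjugates. By (3.2),
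$$h^{n-1}\sum_{|\lambda_j-\lambda|\le1/T}e_j(x)^2\le h^{n-1}\hat\eta(T(P-\lambda))(x,x)\le CB/T.$$

The same argument applies when $h\lambda$ lies in a slightly larger interval than $J$, still inside the interior of $J'$. We sum over windows of length $1/T$ in that range, and use Lemma 5(a) outside it. By Cauchy–Schwarz,
$$h^{n-1}\sum_j|F(\lambda_j-\lambda)|\,|e_j(x)e_j(y)|\le CB/T\qquad\text{if } F(s)=O(\langle Ts\rangle^{-2}\langle s\rangle^{-\infty}).$$
Together with (2.5), this gives (a). The choice $F=T^{-2}|b\beta_T|^2$ gives (b). ∎

## 4. A square function inequality

Fix a real even Schwartz function $\psi$ with $\int\psi^2=1$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Let $\mathcal Q$ be a finite set. Let $\omega=(\omega_Q)_{Q\in\mathcal Q}$ have independent coordinates with density $\psi^2$. For $s\in\mathbb R^{\mathcal Q}$ and $\mathcal Q'\subset\mathcal Q$, write $s(\mathcal Q')=\sum_{Q\in\mathcal Q'}s_Q$.

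**Lemma 8.** *Let $\mathcal Q_1,\dots,\mathcal Q_N\subset\mathcal Q$ have at most $L$ elements each, and suppose that each $Q$ lies in at most $D_0$ of them. Let $0<A_0\le A$. For each $j$, let $X_j$ be a bounded continuous function on $\mathbb R^{\mathcal Q}$ whose distributional Fourier transform is supported in*
$$\Sigma_j=\{s\in[0,\infty)^{\mathcal Q}:\ s(\mathcal Q)\le A,\ s(\mathcal Q_j)\ge A_0\}.$$
*Put $X=\sum_jX_j$ and $S=(\sum_j|X_j|^2)^{1/2}$. Then for every integer $p\ge1$, with $\Pi=2pD_0A/A_0$,*
$$(\mathbb E|X|^{2p})^{1/2}\le\Pi^{p/2}(\mathbb ES^{2p})^{1/2}+(\Pi^{p/2}+N^{p/2})\,\|S\|_\infty^p\,\big(2Ne^{-A_0^2/(32L)}\big)^{1/2}.$$

*Proof.* Put $\Psi(\omega)=\prod_Q\psi(\omega_Q)$, so that $\mathbb E|F|^2=\|F\Psi\|_2^2$ with respect to Lebesgue measure. Define $\Psi_1$ by $\hat\Psi_1=1_{\mathcal B}\hat\Psi$, where
$$\mathcal B=\{v\in[-1,1]^{\mathcal Q}:\ |v(\mathcal Q_j)|\le A_0/4\text{ for all }j\}.$$
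After normalization, $|\hat\Psi|^2$ is the joint density of independent symmetric variables in $[-1,1]$. Hoeffding's inequality and Plancherel's theorem give
$$\|\Psi-\Psi_1\|_2^2\le2Ne^{-A_0^2/(32L)}. \tag{4.1}$$

Expand $X^p\Psi_1=\sum X_{j_1}\cdots X_{j_p}\Psi_1$. The Fourier transform of each term is supported in $\Sigma_{j_1}+\dots+\Sigma_{j_p}+\mathcal B$. We claim that a point $\xi$ lies in at most $\Pi^p$ of these sets.

If $\xi$ lies in the set indexed by $(j_1,\dots,j_p)$, then $\xi(\mathcal Q_{j_i})\ge3A_0/4$ for every $i$. This uses that all vectors in the sets $\Sigma_j$ are nonnegative. Now fix one decomposition $\xi=s+v$ with $s\ge0$, $s(\mathcal Q)\le pA$ and $v\in\mathcal B$. Every $j$ with $\xi(\mathcal Q_j)\ge3A_0/4$ has $s(\mathcal Q_j)\ge A_0/2$. Since $\sum_js(\mathcal Q_j)\le D_0pA$, there are at most $\Pi$ such $j$. This proves the claim.

By Plancherel's theorem and Cauchy–Schwarz,
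$$\|X^p\Psi_1\|_2^2\le\Pi^p\sum\|X_{j_1}\cdots X_{j_p}\Psi_1\|_2^2=\Pi^p\|S^p\Psi_1\|_2^2.$$
Take square roots and replace $\Psi_1$ by $\Psi$ on both sides, using (4.1) and $|X|\le N^{1/2}S$. ∎

## 5. One random layer

Fix parameters $\sigma,\theta$ with
$$0<\sigma\le\theta,\qquad(k_0+\tfrac12)\theta+3\sigma\le1. \tag{5.1}$$
Then $\theta\le1/(10n)$. Put
$$\ell=h^\theta,\qquad T_*=\ell^{-(n-1)/2}\le h^{-1/20}.$$

Let $\mathcal Q$ be a maximal $\ell$-separated subset of $(M,g_*)$. Multiplying a standard partition of unity by $\zeta$, we obtain smooth functions $V_Q$ with
$$V_Q\ge0,\qquad\sum_QV_Q=\zeta,\qquad\operatorname{supp}V_Q\subset B_{g_*}(Q,2\ell),\qquad\|V_Q\|_{C^j}\le C_j\ell^{-j}.$$
With $\omega$ as in §4, define the random function
$$\phi=h^{1-\sigma}\ell^{-1/2}\sum_Q\omega_QV_Q. \tag{5.2}$$
Its law depends neither on $g$ nor on $K$.

Let $\Omega$ be the event $\max_Q|\omega_Q|\le h^{-\sigma}$. Since $\psi$ is Schwartz, $\mathbb P(\Omega^c)=O(h^\infty)$. The supports of the $V_Q$ have bounded overlap, so on $\Omega$
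$$\|\phi\|_{C^j}\le C_jh^{1-2\sigma-(j+1/2)\theta}, \tag{5.3}$$
with $C_j$ independent of $\theta$ and $\sigma$.

Let $g\in\mathcal G(K)$ and $\tilde g=e^{2\phi}g$. On $\Omega$, for small $h$, (5.3) gives
$$\tilde g\in\mathcal G(2K),\qquad\|\phi\|_{C^2}\le h^{3/4}. \tag{5.4}$$

We write $F\prec G$ if $\mathbb P(F>h^{-\epsilon}G)=O(h^\infty)$ for every $\epsilon>0$. The bound must be uniform in $g\in\mathcal G(K)$ and in the parameters $x,y,\lambda,T$ that occur.

**Proposition 9.** *We have*
$$h^{n-1}\sup\{|R_{\tilde g}(x,y,\lambda)|:\ x,y\in Z,\ 1\le h\lambda\le2\}\prec 1/T_*.$$

*Proof.* In this proof $P$, $u_y$, $Y_T$, $\mathcal Y_T$ and $E_\lambda$ refer to $\tilde g$. Let $4\tau\le T\le T_*$, $x,y\in Z$ and $h\lambda\in J$, where $J\subset(0,\infty)$ is any fixed compact interval.

**Step 1: a model that is linear in $\omega$.** For every $\omega\in\mathbb R^{\mathcal Q}$, define a self-adjoint operator on $L^2(M,g)$ by
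$$H=\frac{\Delta_g-\lambda^2}{2\lambda}-\lambda\phi.$$
Define also
$$f_y(z)=\mathcal A_g(z,y)\exp\Big(i\lambda d_g(z,y)+i\lambda\int_{[y,z]}\phi\Big),\qquad X(\omega)=\int_Mf_y\cdot\beta_T(H)f_x\,dv_g.$$

We work on $\Omega$ for the rest of this step. Lemma 5(c), Lemma 6 and (5.4) give $\|u_y-f_y\|_{L^2}\le Ch^{1/2}$, and likewise at $x$.

Put $\tilde H=P-\lambda$. The conformal change formula is $\Delta_g=e^{2\phi}\Delta_{\tilde g}+(n-2)\langle\nabla\phi,\nabla\,\cdot\,\rangle_g$. Since $\Delta_{\tilde g}=(\lambda+\tilde H)^2$, it gives
$$H-\tilde H=(e^{2\phi}-1)\tilde H+\frac{e^{2\phi}}{2\lambda}\tilde H^2+\frac\lambda2(e^{2\phi}-1-2\phi)+\frac{n-2}{2\lambda}\langle\nabla\phi,\nabla\,\cdot\,\rangle_g.$$
Let $v(t)=e^{-it\tilde H}u_x$. By Lemma 5(a), for all $t$,
$$\|v\|+\|\tilde Hv\|+\|\tilde H^2v\|+\lambda^{-1}\|\nabla v\|\le C.$$
Hence $\|(H-\tilde H)v(t)\|\le Ch^{1/2}$ by (5.4). Duhamel's formula gives $\|v(t)-e^{-itH}u_x\|\le Ch^{1/2}t$ for $t\geq0$. Integrating over $[0,T]$, we obtain
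$$\|\beta_T(P-\lambda)u_x-\beta_T(H)f_x\|\le Ch^{1/2}T^2. \tag{5.5}$$
By (3.1) and $dv_{\tilde g}=e^{n\phi}dv_g$, it follows that
$$|\lambda^{1-n}Y_T(x,y,\lambda)-X|\le Ch^{1/2}T^2\le CT/T_*. \tag{5.6}$$

**Step 2: sectors.** Take a maximal $\ell$-separated subset of the unit sphere of $(T_yM,g)$. Its Voronoi cells give a Borel partition $\mathcal C_1,\dots,\mathcal C_N$ of the sphere, with $N\le C\ell^{1-n}$. Put
$$\Gamma_j=\{\exp_y(rv):\ \tau\le r\le2\tau,\ v\in\mathcal C_j\},\qquad X_j=\int_{\Gamma_j}f_y\cdot\beta_T(H)f_x\,dv_g.$$
Then $X=\sum_jX_j$. The sets $\Gamma_j$ are disjoint, and $\|f_y\|_{L^2(\Gamma_j)}\le C\ell^{(n-1)/2}$. By Cauchy–Schwarz, for every $\omega$,
$$S:=\Big(\sum_j|X_j|^2\Big)^{1/2}\le\frac C{T_*}\|\beta_T(H)f_x\|\le C. \tag{5.7}$$

Let $\mathcal Q_j$ be the set of $Q$ for which $\operatorname{supp}V_Q$ meets the tube
$$\{\exp_y(rv):\ \tau/2\le r\le\tau,\ v\in\mathcal C_j\}.$$
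This tube lies within distance $C\ell$ of a geodesic segment, so $|\mathcal Q_j|\le L:=C/\ell$. A support that meets one of the tubes subtends an angle $O(\ell)$ at $y$. So each $Q$ lies in at most $D_0=O(1)$ of the sets $\mathcal Q_j$. Since $\zeta=1$ on the tubes,
$$\sum_{Q\in\mathcal Q_j}\int_{[y,z]}V_Q\ge\tau/2\qquad(z\in\Gamma_j). \tag{5.8}$$

**Step 3: Fourier support in $\omega$.** Write $\lambda\phi=\kappa\,\omega\cdot V$, where $V=(V_Q)_Q$ and $\kappa=\lambda h^{1-\sigma}\ell^{-1/2}$. We claim that the $X_j$ satisfy the hypothesis of Lemma 8 with
$$A=\kappa(T+4\tau),\qquad A_0=\kappa\tau/2.$$
They are bounded and continuous in $\omega$, so only the support condition needs proof.

Let $H_0=(\Delta_g-\lambda^2)/(2\lambda)$, which does not depend on $\omega$. By the Trotter product formula, $e^{-itH}$ is the strong limit of
$$\big(e^{-itH_0/r}\,e^{i(t/r)\kappa\,\omega\cdot V}\big)^r\qquad(r\to\infty).$$
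Substitute this product for $e^{-itH}$ in $\int_{\Gamma_j}f_y\cdot e^{-itH}f_x\,dv_g$, where $0\le t\le T$. Then $\omega$ enters only through $r+2$ multiplication operators of the form $e^{i\omega\cdot v(z)}$. Their frequency functions are:

* $v(z)=\kappa\int_{[y,z]}V$ on $\Gamma_j$, from $f_y$;
* $v(z)=\kappa(t/r)V(z)$ on $M$, occurring $r$ times;
* $v(z)=\kappa\int_{[x,z]}V$ on $\operatorname{supp}f_x$, from $f_x$.

All these vectors have nonnegative entries. Their entries sum to at most $2\kappa\tau$, $\kappa t/r$ and $2\kappa\tau$ respectively. By (5.8), the first satisfies $v(\mathcal Q_j)\ge A_0$. So any sum of one value from each of the $r+2$ factors lies in $\Sigma_j$.

Approximate each $v$ uniformly by simple functions with values in its range. The integral becomes a trigonometric polynomial in $\omega$ with frequencies in $\Sigma_j$. It is bounded by $\|f_x\|\|f_y\|$, because all the factors are unitary. Uniformly bounded pointwise limits preserve Fourier support in the closed set $\Sigma_j$. We pass to the limit in the simple functions, then let $r\to\infty$, and then integrate in $t$. This proves the claim.

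We have $A/A_0\le CT$ and $A_0^2/L\ge ch^{-2\sigma}$. Lemma 8 and (5.7) now give, for each fixed $p$,
$$\|X\|_{L^{2p}(\mathbb P)}\le C_pT^{1/2}\|S\|_{L^{2p}(\mathbb P)}+O(h^\infty). \tag{5.9}$$

**Step 4: a self-improving bound.** We show that, for $0\le\gamma\le1$,
$$\mathcal Y_T(J')\prec h^{-\gamma}\quad\Longrightarrow\quad\mathcal Y_T(J)\prec\frac T{T_*}\,h^{-\gamma/2}. \tag{5.10}$$
Assume the left side. By (5.7), (5.5) and Lemma 7(b),
$$S\prec T_*^{-1}T^{1/2}h^{-\gamma/2}.$$
Since $S\le C$ for every $\omega$, it follows that
$$\|S\|_{L^{2p}(\mathbb P)}\le C_{p,\epsilon}\,h^{-\epsilon}\,T_*^{-1}T^{1/2}h^{-\gamma/2}$$
for all $p$ and all $\epsilon>0$. Insert this into (5.9) and apply Markov's inequality with $p$ arbitrarily large. This gives $|X|\prec(T/T_*)h^{-\gamma/2}$. By (5.6), the same bound holds for $h^{n-1}|Y_T(x,y,\lambda)|$, uniformly in $x,y,\lambda$.

It remains to take the supremum. On $\Omega$, elliptic estimates give $\|e_j\|_{C^1}\le C\langle\lambda_j\rangle^{n+2}$. With Lemma 5(a), this shows that $Y_T$ has Lipschitz constant at most $h^{-C}$ on $Z\times Z\times h^{-1}J$. Take a deterministic net of mesh $h^{C+1}$ in this set. It has polynomially many points, so a union bound proves (5.10).

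The trivial bound on $Y_T$ gives $\mathcal Y_T(J)\prec h^{-1}$ for every $J$. Since $T\le T_*$, applying (5.10) $r$ times gives $\mathcal Y_T(J)\prec h^{-2^{-r}}$ for every $J$ and every fixed $r$. Hence $\mathcal Y_T(J)\prec1$ for every $J$. One more application of (5.10) gives
$$\mathcal Y_T(J)\prec T/T_*\qquad(4\tau\le T\le T_*). \tag{5.11}$$

**Step 5: conclusion.** Let $T_i=4\tau\,2^i$, and let $I$ be the largest integer with $T_{I+1}\le T_*$. Then $T_I\ge T_*/4$ and $I=O(\log(1/h))$. Write
$$R_{\tilde g}=\big(E_\lambda^{T_0}-W_\lambda(d_{\tilde g})\big)+\sum_{i=0}^{I-1}\big(E_\lambda^{T_{i+1}}-E_\lambda^{T_i}\big)+\big(E_\lambda-E_\lambda^{T_I}\big).$$
Multiply by $h^{n-1}$ and take suprema. On $\Omega$, the first term is $O(h^{1/2})$ by Lemma 5(b). Each term of the sum is $\prec1/T_*$, by Lemma 7(c) and (5.11) with $T=T_{i+2}$. The last term is $\prec1/T_*$, by Lemma 7(a) and (5.11). ∎

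## 6. Proofs of the theorems

All events below are Borel. Indeed, $F(\Delta_g)(x,y)$ is continuous in $g$ when $F$ is continuous with compact support. The kernel $E_\lambda(x,y)$ is a pointwise limit of such kernels, and the suprema can be taken over countable sets.

### Proof of Theorem 1

Choose $\theta$ with $\frac{2\delta}{n-1}<\theta<\frac2{2k+1}$. Then choose $0<\sigma\le\theta$ with $(k+\frac12)\theta+3\sigma\le1$, so that (5.1) holds. Let $\phi_1,\phi_2,\dots$ be independent, with $\phi_m$ given by (5.2) for $h=2^{-m}$.

By (5.3) and the Borel–Cantelli lemma, almost surely $\|\phi_m\|_{C^k}\le C2^{-\sigma m}$ for all large $m$. So $\phi=\sum_m\phi_m$ converges in $C^k$, and it is supported in $\operatorname{supp}\zeta\subset U$. Let $\mu$ be its law.

Fix $g_0$, and put $g=e^{2\phi}g_0$ and $g_m=e^{2(\phi-\phi_m)}g_0$. Then $g=e^{2\phi_m}g_m$, and $g_m$ is independent of $\phi_m$. Let $\mathcal E_m$ be the event
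$$\sup\{|R_g(x,y,\lambda)|:\ x,y\in Z,\ 2^m\le\lambda\le2^{m+1}\}>2^{m(n-1-\delta)}.$$
Condition on $g_m$ and apply Proposition 9, which is uniform over $\mathcal G(K)$. Since $\delta<\theta(n-1)/2$, for each integer $K$ and all large $m$ we get
$$\mathbb P\big(\mathcal E_m\cap\{g_m\in\mathcal G(K)\}\big)\le2^{-m}. \tag{6.1}$$
By Borel–Cantelli, almost surely, for every integer $K$ only finitely many of the events in (6.1) occur. Almost surely $g_m\to g$ in $C^k$, so all the $g_m$ lie in a single $\mathcal G(K)$. Hence only finitely many $\mathcal E_m$ occur. ∎

### Proof of Theorem 2

For each integer $q\ge q_0:=k_0+4$, the parameters $\theta=\sigma=1/q$ satisfy (5.1), and $1/T_*\le h^{1/(2q)}$. Choose a strictly increasing sequence $m_q$ such that the following hold for all $m\ge m_q$, with $h=2^{-m}$ and these parameters:

1. $\mathbb P(\Omega^c)\le2^{-m}$.
2. For every base metric in $\mathcal G(q)$, the quantity in Proposition 9 exceeds $h^{1/(4q)}$ with probability at most $2^{-m}$.
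3. $\Lambda(2^{m+1})\le h^{-1/(4q)}$.

This is possible by Proposition 9 and the hypothesis $\Lambda(\lambda)=\lambda^{o(1)}$.

Take independent layers $\phi_m$, using the parameter $q=q(m)$ when $m_q\le m<m_{q+1}$. Put $\phi_m=0$ for $m<m_{q_0}$. By (5.3) and Borel–Cantelli, almost surely for all large $m$ and all $j$,
$$\|\phi_m\|_{C^j}\le C_j\,2^{-m(1-(j+5/2)/q(m))}.$$
Since $q(m)\to\infty$, the series $\phi=\sum\phi_m$ converges in $C^\infty$. Let $\mu$ be its law.

Define $\mathcal E_m$ as before, with threshold $2^{m(n-1)}/\Lambda(2^{m+1})$. Then (6.1) holds as soon as $q(m)\ge K$. The argument above gives the first estimate of the theorem.

For the derivatives, we first check that every smooth metric satisfies
$$\nabla^r_{x,y}R_g=O(\lambda^{n-1+r})\qquad\text{for } d_g(x,y)\le\tfrac34\operatorname{inj}(g). \tag{6.2}$$
Lemma 5(a) and elliptic estimates on balls of radius $1/\lambda$ give
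$$\sum_{|\lambda_j-\lambda|\le1}|\nabla^re_j(x)|^2\le C\lambda^{n-1+2r}.$$
By (2.5), the difference $E_\lambda-E_\lambda^{4\tau}$ therefore obeys the bound in (6.2).

With $\nu_0$ large enough, the error in (2.2) is $O(|t|)$ in $C^r$. Write $\mathcal K[F](d)=(2\pi)^{-n}\int e^{iv\cdot\xi}F(|\xi|)\,d\xi$, where $v=\exp_y^{-1}x$ is expressed in a local orthonormal frame. Apart from that error, every term of $E_\lambda^{4\tau}-\alpha_0W_\lambda$ is a smooth multiple of such an integral with $F=O(\langle s-\lambda\rangle^{-\infty})$. These terms obey the bound.

Finally, $\alpha_0-1=\sum_ic_i(x,y)v_i$ with smooth $c_i$. By the divergence theorem, $v_iW_\lambda$ is the integral over $|\xi|=\lambda$ of $e^{iv\cdot\xi}$ times a bounded function of $\xi$. So $(\alpha_0-1)W_\lambda$ also obeys the bound, which proves (6.2).

Now apply the first estimate of the theorem with $\Lambda^2$ in place of $\Lambda$, and with a compact neighbourhood of $Z$ in $U$ in place of $Z$. On balls of radius $1/\lambda$ in $M\times M$, rescaled to unit size, use
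$$\|F\|_{C^r}\le C\|F\|_{C^0}^{1/2}\|F\|_{C^{2r}}^{1/2}.$$
Together with (6.2), this gives the derivative estimates. ∎

### Proof of Corollary 3

Integrating $R_g(x,x,\lambda)$ over $M$ gives the counting function estimate. The number $e_j(x)^2$ is at most the jump of $R_g(x,x,\cdot)$ at $\lambda_j$, which gives the sup-norm bound. By (2.1),
$$W_{\lambda+\eta}(d)-W_\lambda(d)=(2\pi)^{-n}\eta\lambda^{n-1}\mathsf j(\lambda d)+O(\lambda^{n-3/2}).$$
The last claim follows from $\mathsf j(u)=(2\pi)^{n/2}u^{-(n-2)/2}J_{(n-2)/2}(u)$. ∎

## 7. Proof of Proposition 4

We use a Liouville-type Baire category argument. Let $u$ and $\vartheta$ be latitude and longitude on $S^2$. Fix an even $\eta\in C_c^\infty((-\frac\pi2,\frac\pi2);[0,1])$ equal to $1$ on $[-1,1]$. For $\alpha\in[0,1]$, put
$$g_\alpha=(1+\alpha\eta(u))^2du^2+\cos^2u\,d\vartheta^2,\qquad x_0=(0,0).$$

**For all but countably many $\alpha$, the point $x_0$ is non self-focal.** Consider a geodesic with Clairaut constant $\pm c$, where $0<c<1$. Between consecutive crossings of the equator, its longitude changes by $\pm(\pi+\alpha\Phi(c))$, where
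$$\Phi(c)=2\int_0^{\arccos c}\frac{c\,\eta(u)\,du}{\cos u\sqrt{\cos^2u-c^2}}>0.$$
So it can return to $x_0$ only if $\alpha\Phi(c)\in\pi\mathbb Q$. For $\alpha>0$, this condition describes a countable union of level sets of $\Phi$. Only countably many level sets have positive measure, and each of these excludes only countably many $\alpha$.

**For rational $\alpha$, the remainder at $x_0$ is not $o(\lambda)$.** Write $1+\alpha=p/q$ and $\vartheta'=q\vartheta/p$. On the band $|u|<1$, the metric $g_\alpha$ is $(p/q)^2$ times the round metric in the coordinates $(u,\vartheta')$.

On the round sphere, for even $l$, consider the spherical harmonics
$$G_\beta=(X_1+i(X_2\cos\beta+X_3\sin\beta))^l,\qquad F_l=\int_{-1/4}^{1/4}G_\beta\,d\beta.$$
We have the standard formulas $\langle G_\beta,G_{\beta'}\rangle=\|G_0\|^2\cos^{2l}\frac{\beta-\beta'}2$ and $\|G_0\|^2\le Cl^{-1/2}$. They give $\|F_l\|^2\le C/l$. On $|u|\ge1/2$, the function $F_l$ and its gradient are exponentially small. On the equator, $F_l=1/2$ when $\vartheta'\in\pi\mathbb Z$, and $F_l\to0$ at all other points.

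Sum the rotations of $F_l$ through the $p$ multiples of $2\pi/p$ in $\vartheta'$. The sum is $2\pi/q$-periodic in $\vartheta$, so it is well defined on the band. Multiply it by a cutoff in $u$ that is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. For large even $l$, we obtain functions $v_l$ with
$$|v_l(x_0)|\ge\tfrac14,\qquad\|v_l\|^2\le C/l,\qquad\|(\Delta_{g_\alpha}-\mu_l^2)v_l\|\le Ce^{-cl},\qquad\mu_l=\tfrac qp\sqrt{l(l+1)}.$$
The spectral component of $v_l$ outside $(\mu_l-1/l,\mu_l+1/l]$ is exponentially small in $H^2\subset C^0$. By Cauchy–Schwarz,
$$E_{\mu_l+1/l}(x_0,x_0)-E_{\mu_l-1/l}(x_0,x_0)\ge cl.$$
The main term $W_\lambda(0)$ changes by only $O(1)$ on this interval. So the remainder is not $o(\lambda)$.

**Conclusion.** For $N\in\mathbb N$, let
$$\mathcal F_N=\{\alpha\in[0,1]:\ |R_{g_\alpha}(x_0,x_0,\lambda)|\le N\lambda/\Lambda(\lambda)\text{ for all }\lambda\ge1\}.$$
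This set is closed. Indeed, if $\alpha_i\to\alpha$, the bound passes to the limit at every $\lambda$ that is not an eigenfrequency of $g_\alpha$. It then holds for all $\lambda$ by right continuity.

The set $\mathcal F_N$ contains no rational number, so it is nowhere dense. By Baire's theorem, uncountably many $\alpha$ lie outside $\bigcup_N\mathcal F_N$. For all but countably many of them, $x_0$ is non self-focal. ∎
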